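\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Rem}{\medskip\noindent\textbf{Remark.}\hspace{10pt}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\RG}{\mathcal{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}[1]{\mathbf{1}_{\{#1\}}}

\begin{document}

\title{The Dimension and Scaling Limit of Diffusion Limited
Aggregation on Diamond Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study DLA on the diamond hierarchical lattice of dimension $d$ and
scale factor $s$. For every $d$ and all large enough $s$, we show that
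the growth exponent exists: a cluster of height $R=s^k$ has on average
$(c+o(1))R^D$ particles, where $D<d$. The rescaled cluster converges in
distribution to a random compact set of Hausdorff dimension $D$.

We also compute $D$ to first order. For fixed $d$ and $s\to\infty$,
$$ d-D\sim \frac{\pi}{6\sqrt{d-1}}\; s^{-1/2}(\log s)^{-3/2}. $$
The proof shows that an exact renormalization map is a contraction.
\end{abstract}

\section{Introduction}

In Diffusion Limited Aggregation (DLA), due to Witten and Sander
\cite{WS}, random walkers arrive one at a time from far away and freeze
when they reach a growing cluster. On $\Z^d$ it is believed that a
cluster of radius $R$ has about $R^D$ particles for some $D<d$, and that
it has a random fractal scaling limit. Kesten's upper bounds on the
radius \cite{Ke1,Ke2} give no information on the existence of $D$, and it
is not known that the radius of a cluster of $t$ particles is of larger
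order than $t^{1/d}$ (see \cite{DJ}). Benjamini and Yadin \cite{BY}
proved that DLA ``grows arms'' on a cylinder $G\times\N$ over a rapidly
mixing graph: it uses $O(|G|/\log\log|G|)$ particles per layer. They
conjectured a bound $|G|^\gamma$ with $\gamma<1$.

We work on the diamond lattices \cite{BO}, the graphs on which the
Migdal--Kadanoff renormalization of $\Z^d$ is exact. A diamond of height
$R$ has $R^d$ edges and resistance $R^{2-d}$, like a piece of the
cylinder over a $(d-1)$-dimensional torus. All vertices at a given height
are equivalent, so a flat front would stay flat in the absence of noise.
The lattice depends on an integer scale factor $s$, which we take large
but fixed. We prove three results.

First, the growth exponent exists, with no logarithmic correction
(Theorem \ref{thm:main}). The number of particles needed to cross the
diamond, divided by $R^D$, converges in distribution to a non-constant
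limit. We find $d-D$ to first order in $s$, and in particular $D<d$.

Second, the cluster has a scaling limit (Theorem \ref{thm:limit}). The
convergence holds along the full sequence of diamonds.

Third, $D$ is the Hausdorff dimension of the limit (Theorem
\ref{thm:dim}). It also governs DLA from a single seed in the infinite
lattice, whose radius is almost surely $t^{1/D+o(1)}$ (Theorem
\ref{thm:radius}).

These results do not settle the corresponding questions on $\Z^d$, or on
the product cylinders of \cite{BY}. Nor do they cover small values of
$s$; see Conjecture \ref{conj:all}.

Growth exponents are known for a weighted version of DLA on trees
\cite{BPP}, for certain long-range walks on $\Z$ \cite{AABK}, and on the
spanning-tree-weighted random planar map \cite{GP}. We know of no
published proof that external DLA on a deterministic graph converges to a
fractal limit. Non-rigorous renormalization schemes for DLA appear in
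\cite{Na,WSR,Ha}. The idea that the dimension is set by an unstable
competition between sibling branches, which amplifies microscopic noise,
is due to Halsey and Leibig \cite{HL}. Our tools are exponential clocks
(as in \cite{BPP}), Lindeberg's replacement method, and the contraction
method for distributional recursions (see \cite{NR}). Non-Gaussian
renormalization limits have been constructed in other hierarchical models,
for example in \cite{BS,Cl}.

Section \ref{scn:def} defines the process and derives its recursion.
Section \ref{scn:contr} proves that the recursion contracts (Theorem
\ref{thm:contr}); a sketch follows the statement. Sections
\ref{scn:limit} and \ref{scn:dim} treat the scaling limit and the
dimension. We end with some questions, and an appendix containing the
local limit theorem that we use.

\subsection{Notation}

Fix $a\geq1$. Throughout, $b,s$ are integers with $2\leq b\leq s^a$, and
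$s$ is large in terms of $a$. Set $\eta=10^{-3}$ and $K=10a+10$. Constants
$C,c>0$, and those implicit in $O(\cdot)$, depend only on $a$, except in
Section \ref{scn:dim}, where they may depend on $b$ and $s$. The letter
$L$ stands for a factor $(\log s)^C$. All of these may change between
occurrences. We write $\nu f$ for the expectation of $f$ under $\nu$.

Let $\|X\|_\psi=\inf\{x>0:\E e^{|X|/x}\leq2\}$. If $\|X_i\|_\psi\leq x$
for $1\leq i\leq n$, then $\|\max_i|X_i|\|_\psi\leq Cx\log(2n)$. If the
$X_i$ are also independent and centered, then
$\|\sum_iX_i\|_\psi\leq Cx\sqrt n$, by Bernstein's inequality.

\section{Diamond DLA}\label{scn:def}

\subsection{Definition}

Let $H_0$ be a single edge, whose ends are called the \emph{bottom} and
\emph{top terminals}. A \emph{branch} consists of $s$ copies of $H_k$
joined in series, and $H_{k+1}$ consists of $b$ branches joined in
parallel. So $H_k$ has height $s^k$, it has $(bs)^k$ edges, and its
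dimension is
$$ d=1+\log b/\log s . $$
The copies of $H_{k-j}$ from which $H_k$ is built are its \emph{cells of
depth $j$}. Each has a \emph{parent} of depth $j-1$.

The cluster starts as the bottom terminal of $H_k$. Each particle performs
a simple random walk from the top terminal until it hits the cluster, and
the last vertex it visited before that is added. (This is the edge rule,
as in \cite{GP}; in \cite{BY} particles stop on the outer boundary.) The
process ends when the top terminal is added. Let $A^{(k)}$ be the final
cluster and $M_k$ the number of particles used.

\subsection{The profile of a cell}

Ground the cluster and send current in at the top terminal. A particle
enters the cluster through a given edge with probability equal to the
fraction of the current carried by that edge. So we may construct the
process as follows. Give the edges independent exponential thresholds of
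mean $1$. When the charge delivered to the cluster by an edge reaches its
threshold, add the other end of that edge.

Let $N$ be the total charge at the end, and set $m_k=\E N$. As a function
of the charge, the particles form a Poisson process of rate $1$. Hence
\begin{equation}\label{eq:poisson}
\E M_k=m_k,\qquad \E(M_k-N)^2=m_k .
\end{equation}
Let $r(q)$ be the resistance between the cluster and the top after charge
$q$, divided by its initial value. It is non-increasing. Define
$$ W(q)=\int_0^q r(x)\,dx,\qquad \tau=W(N),\qquad Y=(N,\tau). $$
The graph of $W$ over $[0,N]$ is called the \emph{profile}, and $Y$ is its
\emph{endpoint}.

Once both terminals of a cell are occupied, no current enters it. By
induction the cluster therefore only grows upwards. While only the bottom
terminal of a cell is occupied, all current enters the cell at its top and
is distributed as if the cell were isolated. Thus each cell runs through
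its own profile, which is a function of its own thresholds, and the rest
of the lattice determines only the speed.

Consider one branch of $H_{k+1}$. Number its cells $i=0,\ldots,s-1$
\emph{from the top}, and set
$$ \xi_i=iN_i+\tau_i,\qquad
Z_j=(P_j,B_j)=\sum_{i\geq j}(N_i,\xi_i),\qquad (S,T)=Z_0 . $$
Take the resistance of an empty cell as the unit, and apply unit voltage
to $H_{k+1}$. While cell $i$ is growing, the branch has resistance
$i+r_i(q)$. So the charge $Q(t)$ received by the branch up to time
$t\leq T$ is given by
\begin{equation}\label{eq:Q}
Q\big(B_{i+1}+iq+W_i(q)\big)=P_{i+1}+q,\qquad 0\leq q\leq N_i .
\end{equation}
The branches $l=1,\ldots,b$ evolve independently until the first of them
is complete, at time $T_{\min}=\min_lT_l$. We say that this branch
\emph{wins}. The initial resistance of $H_{k+1}$ is $s/b$, so its
function $W$ equals $bt/s$ at time $t$. Hence its profile, dilated by
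$1/(bs)$, is the curve
\begin{equation}\label{eq:parent}
\Big(\frac1{bs}\sum_{l=1}^bQ_l(t),\ \frac t{s^2}\Big),
\qquad 0\leq t\leq T_{\min}.
\end{equation}
Denote its endpoint by $Y^+=(N^+,\tau^+)$.

Suppose that the cells have independent profiles of law $\nu$, with
$\nu N=1$. Let $\nu^+$ be the law of (\ref{eq:parent}), let
$\mu(\nu)=\E N^+$, and let $\RG\nu$ be the law of (\ref{eq:parent})
dilated by $1/\mu(\nu)$. If $\nu_k$ is the law of the profile of $H_k$
dilated by $1/m_k$, then
\begin{equation}\label{eq:RG}
\nu_{k+1}=\RG\nu_k,\qquad m_{k+1}=bs\,\mu(\nu_k)\,m_k .
\end{equation}

\subsection{The growth exponent exists, for large $s$}

Let $G_1,\ldots,G_b$ be independent standard normal variables, and set
$$ U=\frac1b\sum_{l=1}^b\sqrt{G_l-\min_jG_j},\qquad
u=\E U,\qquad v=\Var\,U . $$

\begin{thm}\label{thm:main}
For every $a\geq1$ there is $s_0(a)$ such that, whenever $s\geq s_0(a)$
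and $2\leq b\leq s^a$, there is $D\in(1,d)$ with the following properties.
\begin{enumerate}
\item $\E M_k/s^{Dk}$ converges to a positive finite limit as
$k\to\infty$.
\item $M_k/s^{Dk}$ converges in distribution to a positive random variable
with no atoms.
\item $1-s^{D-d}=\big(1+O(s^{-1/10})\big)\,2u\sqrt{v/(3s)}$. In
particular, as $b,s\to\infty$,
$$ d-D\sim\frac{\pi}{6\log s\,\sqrt{s\log b}} . $$
\end{enumerate}
\end{thm}

Theorem \ref{thm:main} will be deduced from Theorem \ref{thm:contr}. Its
hypotheses are in force for the rest of the paper.

\Rem A stack of copies of $H_k$ is a hierarchical cylinder, with $n=b^k$
edges between consecutive layers. The copies are crossed one after the
other. So DLA on this cylinder uses on average $(c_0+o(1))n^\gamma$
particles per layer, where $c_0>0$ and $\gamma=(D-1)/(d-1)<1$. This is a
sharp hierarchical counterpart of Conjecture 2.2 of \cite{BY}.

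\begin{conj}\label{conj:all}
Parts 1 and 2 of Theorem \ref{thm:main} hold also for $b=s=2$.
\end{conj}

\section{The renormalization map contracts}\label{scn:contr}

Let $y_0=(1,1/2)$. Let $\K$ be the set of laws of profiles for which
$\E N=1$ and, with $\sigma^2=\Var\,N$,
\begin{gather}
s^{-1/2-\eta}\leq\sigma\leq1,\qquad \|Y-y_0\|_\psi\leq s^\eta\sigma,
\label{eq:K1}\\
\big|\E e^{\mathrm ix(N+\theta\tau)}\big|\leq
\min\Big\{1-s^{-\eta}\min(\sigma^2x^2,1),\ \frac{b^2s^2}{|x|}\Big\}
\quad (x\neq0,\ |\theta|\leq\tfrac12).\label{eq:K2}
\end{gather}
Under $\nu_0$ the variable $N=\tau$ is exponential, so $\nu_0\in\K$. Set
$$ \sigma_*=2v/\sqrt{3s},\qquad
\K_*=\{\nu\in\K:|\sigma/\sigma_*-1|\leq s^{-1/10}\}. $$

Let $\omega(y)=\exp(s^{0.45}|y-y_0|)$. For a profile, let
$$ \Omega=\{(q,w):0\leq q\leq N,\ W(q)\leq w\leq\tau\},\qquad
I_\kappa=\iint_\Omega\kappa(q,w)\,dq\,dw . $$
For $\nu,\tilde\nu\in\K_*$ define
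\begin{align*}
\delta_0&=\sqrt s\,|\sigma^2-\tilde\sigma^2|,\\
\delta_1&=\sup\{|\nu f(Y)-\tilde\nu f(Y)|:|\nabla f|\leq\omega\},\\
\delta_2&=\sup\{|\nu I_\kappa-\tilde\nu I_\kappa|:
|\kappa(q,w)|\leq e^{q+w}\},
\end{align*}
where $f$ is locally Lipschitz on $[0,\infty)^2$. These are finite by
(\ref{eq:K1}), since $v\leq L$. Set
$\delta=\delta_0+s^{-0.05}\delta_1+s^{-0.1}\delta_2$.

\begin{thm}\label{thm:contr}
The map $\RG$ preserves $\K$ and $\K_*$, and every orbit in $\K$ enters
$\K_*$. For $\nu,\tilde\nu\in\K_*$,
$$ \delta(\RG\nu,\RG\tilde\nu)\leq\tfrac34\,\delta(\nu,\tilde\nu),\qquad
|\mu(\nu)-\mu(\tilde\nu)|\leq s\,\delta(\nu,\tilde\nu), $$
and $1-\mu(\nu)=(1+O(s^{-1/10}))\,2u\sqrt{v/(3s)}$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}, given Theorem
\ref{thm:contr}]
The distances $\delta(\nu_k,\nu_{k+1})$ decay geometrically, so
$\mu(\nu_k)$ converges geometrically to some $\mu_\infty$. Define $D$ by
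$s^D=bs\mu_\infty$. Part 1 follows from (\ref{eq:RG}). The laws of $Y$
under $\nu_k$ are tight and Cauchy for $\delta_1$, so they converge. By
(\ref{eq:K2}) the limit of $N$ has no atoms. With (\ref{eq:poisson}) this
gives part 2. The first formula of part 3 is immediate, and gives $1<D<d$.

For the second, let $m=-\min_lG_l$. Given $m$, the other $b-1$ variables
are independent normals conditioned to exceed $-m$. So
$\E\,\Var[U\mid m]=O(\sqrt{\log b}/b)$ and $\E[U\mid m]=(1-1/b)h(m)$,
where $h(x)=\E[\sqrt{G_1+x}\mid G_1>-x]$. As $x\to\infty$ we have
$h(x)\sim\sqrt x$ and $h'(x)\sim1/(2\sqrt x)$. For each $\eps>0$, the
probability that $|m/\sqrt{2\log b}-1|>\eps$ decays as a power of $b$.
It is classical that $\Var\,m\sim\pi^2/(12\log b)$. Hence
$u^2v\sim\frac14\Var\,m\sim\pi^2/(48\log b)$, as required.
\end{proof}

\noindent\textit{Proof Sketch of Theorem \ref{thm:contr}.} The finishing
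times of the branches are nearly Gaussian, with fluctuations of order
$\sigma s^{3/2}$. A branch speeds up as its resistance drops, so a branch
that loses by time $x$ leaves about $\sqrt{2x}$ cells empty. This square
root amplifies small fluctuations and damps large ones. To first order,
$\RG$ acts by $\sigma\mapsto\sqrt{\sigma\sigma_*}$, a map with derivative
$1/2$ at its positive fixed point.

To obtain convergence, the errors in this picture must be bounded in
proportion to the distance between two laws. We change the law of one cell
at a time. A completed cell acts through a sum with a smooth density, so
mainly its variance matters. The rest of its profile affects $Y^+$ only if
the race ends while that cell is growing, and this effect is small.

\subsection{The variance settles down}

For a branch define
$$ \Xi_l=1+\max_{1\leq j\leq s}\Big(\Big|\sum_{i<j}N_i-j\Big|
+\frac1j\Big|\sum_{i<j}\xi_i-\frac{j^2}2\Big|\Big), $$
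and let $\Xi=\max_l\Xi_l$. Suppose that cell $j$ of a branch is growing at
time $t$. Then $(S-Q(t),T-t)$ lies coordinatewise between
$\sum_{i<j}(N_i,\xi_i)$ and $\sum_{i\leq j}(N_i,\xi_i)$. Using
$|\sqrt x-j|\leq|x-j^2|/j$, we get
\begin{equation}\label{eq:det}
|s-Q(t)-j|\leq2\Xi,\qquad |\sqrt{2(T-t)}-j|\leq2\Xi,\qquad
|T-s^2/2|\leq s\Xi .
\end{equation}
These bounds use only the terms of index $j$, $j+1$ and $s$ in the
maximum. For a completed branch the term of index $s$ suffices. They imply
\begin{gather}
\Big|N^+-1+\frac1{bs}\sum_l\sqrt{2(T_l-T_{\min})}\Big|\leq\frac{4\Xi}s,
\label{eq:Nplus}\\
|Y^+-y_0|\leq C\big(\sqrt{\Xi/s}+\Xi/s\big)\leq C\Xi/\sqrt s .
\label{eq:Yplus}
\end{gather}
If the cells have law $\nu\in\K$, then (\ref{eq:K1}) gives
\begin{equation}\label{eq:Xi}
\|\Xi\|_\psi\leq Ls^\eta\sigma\sqrt s .
\end{equation}

We standardize $Z_j$ as follows. Let $e_i=(\sqrt3\,i/s,\ 2-3i/s)$ and
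\begin{equation}\label{eq:hat}
\hat Z_j=\sum_{i\geq j}\zeta_i(Y_i),\qquad
\zeta_i(N,\tau)=\frac{(N-1)e_i+s^{-1}(\tau-\frac12)(\sqrt3,-3)}
{\sigma\sqrt s}.
\end{equation}
Equivalently, if $Z_j=(s-j+x,\ (s^2-j^2)/2+t)$, then
$\hat Z_j=(\sqrt3\,t/s,\ 2x-3t/s)/(\sigma\sqrt s)$. By Lemma
\ref{lem:LLT}, $\hat Z_j$ is close to a standard Gaussian vector when
$j\leq s^{0.6}$. Set
$$ \beta^2=2\sigma/\sqrt{3s}. $$
Then $T_l=\frac12s^2(1+\beta^2X_l)$, where $X_l$ is the first coordinate
of $\hat Z_0$ for branch $l$. Finally, let
$$ T_*=\min_{l\geq2}T_l,\qquad Q_*=\sum_{l\geq2}Q_l,\qquad
G_*=\min_{l\geq2}G_l . $$

\begin{lem}\label{lem:apriori}
Let $\nu\in\K$. Then $\RG\nu\in\K$, and its standard deviation $\sigma'$
satisfies $\sigma'^2=(1+O(s^{-1/8}))\sigma\sigma_*$. Moreover
$1-\mu(\nu)=\beta(u+O(s^{-1/7}))$, and $v\geq1/L$.
\end{lem}

\begin{proof}
By Corollary \ref{cor:gauss} we may assume that
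$|X_l-G_l|\leq Ls^{-1/3}$ for all $l$, outside an event of probability
$bs^{3-K}$. On that event we use the fact that $N^+$ and $U$ have fourth
moments at most $L$. By (\ref{eq:Xi}), $\|\Xi/s\|_\psi\leq Ls^\eta\beta^2$,
and $\beta\leq2s^{-1/4}$. So (\ref{eq:Nplus}) gives
\begin{equation}\label{eq:approx}
\big(\E(N^+-1+\beta U)^2\big)^{1/2}\leq s^{-1/7}\beta .
\end{equation}

Next fix $|\theta|\leq1/2$ and let $V=N^++\theta\tau^+$. If branch $1$
wins, then
\begin{equation}\label{eq:V}
V=\frac{S_1+Q_*(T_1)}{bs}+\frac{\theta T_1}{s^2}.
\end{equation}
Condition on the other branches and integrate by parts in $S_1$. By Lemma
\ref{lem:LLT}, the $S_1$-derivative of the density of $(S_1,T_1)$ has
integral norm at most $C/(\sigma\sqrt s)\leq Cs^\eta$. Summing over the
$b$ possible winners,
\begin{equation}\label{eq:high}
|\E e^{\mathrm ixV}|\leq Cb^2s^{1+\eta}/|x| .
\end{equation}

Let $\mathcal E$ be the event that $\Xi\leq\beta s$ and that
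$|\hat Z_0|\leq L$ for every branch. Then $\Pr[\mathcal E]\geq1/2$, and on
$\mathcal E$ the variable $V$ lies in a fixed interval of length $L\beta$.
On $\mathcal E$, by (\ref{eq:det}), each losing branch ends in a cell of
index at most $L\beta s$. So $Q_*'(T_1)\geq(b-1)/(L\beta s)$, and for
fixed $S_1$ the expression (\ref{eq:V}) increases in $X_1$ at rate at
least $\beta/L$. By Lemma \ref{lem:LLT}, the law of $V$ restricted to
$\mathcal E\cap\{T_1<T_*\}$ therefore has density at most
$$ \frac L\beta\,\E\Big[\sup_{x\leq\min_{l\geq2}X_l}e^{-x^2/2}+s^{-K}\Big]
\leq\frac L\beta\Big(\Pr[G_1\leq G_*+Ls^{-1/3}]+bs^{3-K}\Big)
\leq\frac L{\beta b}. $$
Here we used $e^{-x^2/2}\leq L\Pr[G_1\leq x]+s^{-K}$ and Corollary
\ref{cor:gauss}. So on $\mathcal E$ the density of $V$ is at most
$L/\beta$. It follows that $\Var\,V\geq\beta^2/L$. Also, the probability
that $\mathcal E$ holds and $xV$ is within $\eps$ of a given point modulo
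$2\pi$ is at most $L\eps(1+1/(\beta|x|))$. Choosing $\eps$ to make this
$1/4$, we get
\begin{equation}\label{eq:low}
1-|\E e^{\mathrm ixV}|\geq\min(\beta^2x^2,1)/L .
\end{equation}

Comparing $\Var\,N^+\geq\beta^2/L$ with (\ref{eq:approx}) shows that
$v\geq1/L$. Since $\beta^2v=\sigma\sigma_*$, (\ref{eq:approx}) now gives
the formulas for $\mu$ and $\sigma'$. In particular
$\beta/L\leq\sigma'\leq L\beta$, so $s^{-1/2-\eta}\leq\sigma'\leq1$. By
(\ref{eq:Yplus}) and (\ref{eq:Xi}),
$\|Y^+/\mu-y_0\|_\psi\leq Ls^{\eta/2}\beta\leq s^\eta\sigma'$. This is
(\ref{eq:K1}) for $\RG\nu$, and (\ref{eq:K2}) follows from
(\ref{eq:high}) and (\ref{eq:low}).
\end{proof}

\subsection{Changing one cell}

From now on $\nu,\tilde\nu\in\K_*$, and we use $\sigma_*$ in place of
$\sigma$ in the definitions of $\hat Z_j$ and $\beta$. Note that
$1/L\leq\sigma_*\sqrt s\leq L$.

We pass from $\nu^+$ to $\tilde\nu^+$ in $bs$ steps, changing the law of
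one cell at each step. Consider one step, and label the branches so that
it concerns cell $i$ of branch $1$. Averaging a functional of the parent
over all other cells gives a functional of cell $i$. If this has the form
$h(Y_i)+I_\kappa$, with $|\nabla h|\leq x\omega$ and
$|\kappa|\leq x'e^{q+w}$, then the step \emph{costs} at most
$x\delta_1+x'\delta_2$.

If we fix $Y_i=y$, then
\begin{equation}\label{eq:frozen}
\Xi\leq\Xi_0+3|y-y_0|,\qquad \|\Xi_0\|_\psi\leq Ls^\eta,
\end{equation}
where $\Xi_0$ is the value of $\Xi$ for $y=y_0$. Call $y$ \emph{near} if
$|y-y_0|\leq s^{-0.4}$. For near $y$ we have $|\zeta_i(y)|\leq Ls^{-0.4}$,
so Corollary \ref{cor:gauss} gives $\Pr[T_1\leq T_*]\leq C/b$. For all
other $y$,
\begin{equation}\label{eq:far}
e^{|y-y_0|}\leq s^{-K}\omega(y).
\end{equation}

The following lemma separates the endpoint of a cell from its shape. The
\emph{modified curve} of branch $1$ is the curve $(Q_1(t),t)$, with its
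piece between $Z_{i+1}$ and $Z_i$ replaced by the two segments that meet
at $Z_{i+1}+(0,\tau_i)$. It depends on cell $i$ only through $Y_i$, it
makes sense for every $Y_i\in[0,\infty)^2$, and it satisfies
(\ref{eq:det}).

\begin{lem}\label{lem:line}
Let $g(x,t)$ be locally bounded and locally Lipschitz in $x$, with
$\partial_xg$ locally bounded. Let $j\leq i$, and fix all cells of branch
$1$ except cell $i$. Then
$$ \int_{B_{i+1}}^{B_j}g(Q_1(t),t)\,dt=h(Y_i)+I_\kappa, $$
where $I_\kappa$ refers to cell $i$,
$\kappa(q,w)=\partial_xg\big(Z_{i+1}+(q,iq+w)\big)$, and
$$ |\nabla h|\leq
C(i+1)\big(|g(Z_j)|+(P_j-P_{i+1})\sup|\partial_xg|\big). $$
The supremum is over the modified curve between $Z_{i+1}$ and $Z_j$, and
$|g|$, $|\partial_xg|$ are read as their upper semicontinuous envelopes.
\end{lem}

\begin{proof}
Let $h$ be the integral of $g\,dt$ along the modified curve. By
(\ref{eq:Q}), the region between the two curves is the image of $\Omega$
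under $(q,w)\mapsto Z_{i+1}+(q,iq+w)$, a map that preserves area. This
gives the identity. Moving $Y_i$ by $\eps$ changes $B_j$ by at most
$(i+1)\eps$. After $Z_i$ the curve has slope $dt/dx\leq i$, so to first
order it sweeps an area at most $C(i+1)(P_j-P_{i+1})\eps$. This gives the
bound.
\end{proof}

Note that $\kappa(q,w)$ is the value of $\partial_xg$ at a point of the
modified curve for $y=(q,w)$. So bounds along modified curves control both
$h$ and $\kappa$.

\begin{prop}\label{prop:area}
If $|\kappa(q,w)|\leq e^{2(q+w)}$, then
$|\nu^+I_\kappa-\tilde\nu^+I_\kappa|\leq C\delta_1+Cs^{-2}\delta_2$.
\end{prop}

\begin{proof}
For the parent, $I_\kappa=\int_0^{T_1}g(Q_1(t),t)\,dt$, where
$$ g(x,t)=s^{-2}\,\1{t\leq T_*}
\int_0^{(x+Q_*(t))/(bs)}\kappa(q,t/s^2)\,dq . $$
The part $t\leq B_{i+1}$ does not depend on cell $i$. Apply Lemma
\ref{lem:line} with $j=0$ to the rest, and let $\Theta=e^{4\Xi/s}$. On the
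modified curve $|\partial_xg|\leq C\Theta/(bs^3)$. Also
$|g(Z_0)|\leq C\Theta s^{-2}\1{T_1\leq T_*}$ and $P_0\leq s\Theta$. So
$$ |\nabla h|\leq C\Theta^2s^{-1}\big(\1{T_1\leq T_*}+1/b\big). $$
By (\ref{eq:frozen}), the average of this is at most $C/(bs)$ for near
$y$, and at most $Ce^{|y-y_0|}$ for all $y$. By (\ref{eq:far}), the step
costs at most $C\delta_1/(bs)+C\delta_2/(bs^3)$.
\end{proof}

The next proposition is the main estimate. It says that the endpoint of
the parent is sensitive only to the variance of the cells.

\begin{prop}\label{prop:end}
Let $|\nabla f|\leq\omega^2$. There is a number $\Gamma_f$, linear in $f$,
with $|\Gamma_f|\leq s^{0.51}$ and
$$ \big|\nu^+f(Y)-\tilde\nu^+f(Y)
-\Gamma_f(\sigma^2-\tilde\sigma^2)\big|\leq s^{-0.3}(\delta_1+\delta_2).$$
\end{prop}

\begin{proof}
For $t\leq T_*$ define
$$ \Psi(x,t)=f\Big(\frac{x+Q_*(t)}{bs},\frac t{s^2}\Big)
-f\Big(\frac{s+Q_*(T_*)}{bs},\frac{T_*}{s^2}\Big). $$
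The second term does not involve branch $1$. So in the current step we may
replace $f(Y^+)$ by $F=\Psi(Q_1(T_{\min}),T_{\min})$. In $F$, both
arguments of $f$ are within $C\Xi/\sqrt s$ of $y_0$. If branch $1$ loses,
they differ by at most $C\Xi/(b\sqrt s)$, by (\ref{eq:det}). Hence
\begin{equation}\label{eq:F}
|F|\leq\frac{C\Xi}{\sqrt s}\Big(\frac1b+\1{T_1<T_*}\Big)
\exp(Cs^{-0.05}\Xi).
\end{equation}
Similarly, with $\Xi_*=\max_{l\geq2}\Xi_l$,
\begin{equation}\label{eq:Psi}
|\Psi(x,T_*)|+|\partial_x\Psi(x,T_*)|\leq\frac{1+|x-s|}{bs}
\exp\big(Cs^{-0.05}\Xi_*+s^{-0.55}|x-s|\big).
\end{equation}
Here, for the branch attaining $T_*$, we may replace $\Xi_l$ by
$1+|S_l-s|+|T_l-s^2/2|/s$. By Lemma \ref{lem:LLT}, for $j\leq s^{0.6}$ the
density $\pi_j$ of $Z_j$ satisfies
\begin{equation}\label{eq:pi}
\pi_j(x,t)\leq\frac Ls\exp\Big(-2s^{-3\eta}
\Big(|x-s+j|+\frac{|t-(s^2-j^2)/2|}s\Big)\Big).
\end{equation}

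Let $n=\lceil s^{0.55}\rceil$ and $j=\min(i,n)$. We split $F$ according to
whether $T_*>B_j$.

\medskip\noindent\emph{Case 1: $T_*>B_j$.} This part depends on the cells
of index at least $j$ only through $\hat Z_j$. Let $\Phi(z)$ be the
average of $F\1{T_*>B_j}$ when $\hat Z_j=z$. Its average as a function of
$Y_i=y$ is
$$ h(y)=\int\Phi(z)\,p(z-\zeta_i(y))\,dz, $$
where $p$ is the density of $\hat Z_j$ when $Y_i=y_0$.

By the comment after (\ref{eq:det}), in this case (\ref{eq:F}) holds with
$C\Xi'+L|z|$ in place of $\Xi$. Here $\Xi'$ is defined like $\Xi$ from the
other branches and the top $j$ cells of branch $1$, and
$\|\Xi'\|_\psi\leq Ls^\eta$. Also $|X_1-z_1|\leq Ln\Xi'/s$. Let $\varphi$
be the standard Gaussian density on the plane. Corollary \ref{cor:gauss}
then gives
$$ \int|\Phi|\varphi\leq\frac{Cs^{2\eta}}{b\sqrt s},
\qquad\text{while always}\qquad |\Phi(z)|\leq\exp(Ls^{-0.05}|z|). $$
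Differentiate under the integral and use Lemma \ref{lem:LLT}. For
$\alpha_1+\alpha_2\leq3$ and near $y$,
\begin{equation}\label{eq:derivs}
|\partial_N^{\alpha_1}\partial_\tau^{\alpha_2}h(y)|\leq
\frac{s^{3\eta-\alpha_2}}{b\sqrt s},
\end{equation}
and for all $y$ we have $|\nabla h(y)|\leq s\,e^{|y-y_0|}$. Write
$$ h(y)=\partial_Nh(y_0)(N-1)+\tfrac12\partial_N^2h(y_0)(N-1)^2+h_1(y). $$
For near $y$, Taylor's formula gives
$$ |\nabla h_1(y)|\leq\frac{Cs^{3\eta}}{b\sqrt s}
\Big(|y-y_0|^2+\frac1s\Big)\leq\frac{Cs^{3\eta-1.4}}b\,\omega(y). $$
By (\ref{eq:far}) the last bound holds for all $y$. The linear term has
mean zero under both laws. Define
$$ \Gamma_f=\tfrac12\sum_{\text{steps}}\partial_N^2h(y_0). $$
Then $|\Gamma_f|\leq s^{1/2+3\eta}$, the quadratic terms contribute
$\Gamma_f(\sigma^2-\tilde\sigma^2)$, and the terms $h_1$ cost at most
$Cs^{3\eta-0.4}\delta_1$ in total.

\medskip\noindent\emph{Case 2: $T_*\leq B_j$ and $i<n$.} Here $j=i$. The
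part with $T_*\leq B_{i+1}$ does not depend on cell $i$. In the remaining
part, integrate over $Z_{i+1}$ and the other branches, substituting
$t=T_*-B_{i+1}$. The result is $\int_0^{\xi_i}g(q(t),t)\,dt$, where $q(t)$
is the inverse of $q\mapsto iq+W_i(q)$ and
$$ g(q,t)=\E\int\Psi(x+q,T_*)\,\pi_{i+1}(x,T_*-t)\,dx . $$
By (\ref{eq:Psi}) and (\ref{eq:pi}),
$|g|+|\partial_qg|\leq ns^{4\eta-2}e^{q/4}/b$. Apply Lemma
\ref{lem:line}, with $Z_{i+1}$ moved to the origin. The step costs at most
$Cn^2s^{4\eta-2}(\delta_1+\delta_2)/b$. There are $bn$ such steps, so the
total is at most $Cs^{4\eta-0.35}(\delta_1+\delta_2)$.

\medskip\noindent\emph{Case 3: $T_*\leq B_j$ and $i\geq n$.} Here $j=n$.
Averaging over the other branches gives $\int_0^{B_n}g(Q_1(t),t)\,dt$,
where $g(x,t)\,dt=\E[\Psi(x,T_*);\,T_*\in dt]$. Sum over the branch that
attains $T_*$, and integrate (\ref{eq:Psi}) against its density $\pi_0$.
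We get
$$ |g|+|\partial_xg|\leq
Cb\exp\big(2s^{-0.55}|x-s|-s^{-1-3\eta}|t-s^2/2|\big). $$
A point of the modified curve in a cell of index $m\geq n$ has
$|x-s|\leq m+2\Xi$ and $s^2/2-t\geq m^2/2-2s\Xi$. At such a point the
bound is at most $Cb\exp(-s^{0.09}+3s^{-3\eta}\Xi)$. By Lemma
\ref{lem:line} and (\ref{eq:frozen}), the step costs at most
$s^{-K}(\delta_1+\delta_2)$.

\medskip Adding the three cases proves the proposition.
\end{proof}

\subsection{The derivative of the variance}

\begin{lem}\label{lem:half}
Let $\mu=\mu(\nu)$ and $f(N,\tau)=(N-\mu)^2$. Then
$|\Gamma_f-1/2|\leq1/10$.
\end{lem}

\begin{proof}
We keep the notation of Case 1. Now
$$ F=(N^+-\bar N)(N^++\bar N-2\mu),\qquad \bar N=(s+Q_*(T_*))/(bs), $$
so $|F|\leq L\Xi^2s^{-1}(1/b+\1{T_1<T_*})$. As in (\ref{eq:derivs}),
$|\partial_N^2h(y_0)|\leq s^{5\eta-1}/b$. So the steps with $i<n$
contribute $O(s^{-0.4})$ to $\Gamma_f$.

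Let $i\geq n$. Then
$\partial_N^2h(y_0)=(\sigma_*^2s)^{-1}\int\Phi\,(e_i\cdot\nabla)^2p$. By
Lemma \ref{lem:LLT}, up to an error $O(s^{-1.04}/b)$ this equals
\begin{equation}\label{eq:score}
(\sigma_*^2s)^{-1}\,
\E\big[F\1{T_*>B_n}\big((e_i\cdot\hat Z_n)^2-|e_i|^2\big)\big],
\end{equation}
where $\hat Z_n$ is now an exact standard Gaussian vector. Let $G_1$ be
its first coordinate, and couple $X_l$ with $G_l$ for $l\geq2$ by
Corollary \ref{cor:gauss}. Outside an event of probability $Cbs^{3-K}$, we
have $\Xi\leq s^{2\eta}$, $T_*>B_n$, $|\hat Z_n|\leq L$, and for all $l$,
$|G_l|\leq L$ and $|X_l-G_l|\leq Ls^{-0.1}$. The exceptional event is
negligible by the Cauchy--Schwarz inequality.

Let $\bar U=b^{-1}\sum_{l\geq2}\sqrt{G_l-G_*}$. By (\ref{eq:det}) and
Lemma \ref{lem:apriori}, the numbers $N^+$, $\bar N$, $\mu$ are within
$Ls^{-0.05}\beta$ of $1-\beta U$, $1-\beta\bar U$, $1-\beta u$
respectively. If $G_1>G_*+Ls^{-0.1}$, then branch $1$ loses, and
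$N^+-\bar N=(Q_1(T_*)-s)/(bs)$ is within $Ls^{-0.05}\beta/b$ of
$-\beta(U-\bar U)$. Therefore
$$ \big|F-\beta^2\big((U-u)^2-(\bar U-u)^2\big)\big|\leq
Ls^{-1.05}\big(1/b+\1{G_1\leq G_*+Ls^{-0.1}}\big). $$
The right side has mean $O(s^{-1.04}/b)$, even after multiplication by
$L$. Substitute into (\ref{eq:score}). The variable $\bar U$ is
independent of $\hat Z_n$, and $U$ is independent of its second
coordinate. Since $\beta^2v=\sigma_*^2$,
$$ \partial_N^2h(y_0)=\frac{3i^2}{s^3v}\,
\E\big[(U-u)^2(G_1^2-1)\big]+O(s^{-1.04}/b). $$
Multiplying all the $G_l$ by $\lambda$ multiplies $U$ by $\sqrt\lambda$.
Differentiating their joint density in $\lambda$, and using symmetry,
$$ b\,\E\big[(U-u)^2(G_1^2-1)\big]
=\frac d{d\lambda}\E(\sqrt\lambda\,U-u)^2\Big|_{\lambda=1}=v . $$
Summing over the steps gives $\Gamma_f=1/2+O(s^{-0.04})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:contr}}

\begin{proof}
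By Lemma \ref{lem:apriori}, $\RG$ preserves $\K$ and halves
$\log(\sigma/\sigma_*)$ up to an error $O(s^{-1/8})$. So it preserves
$\K_*$, and every orbit enters $\K_*$. Since $u\geq c$, the same lemma
gives the formula for $1-\mu$.

Let $\nu,\tilde\nu\in\K_*$, with $\mu=\mu(\nu)$ and
$\tilde\mu=\mu(\tilde\nu)$. Primes denote the distances between $\RG\nu$
and $\RG\tilde\nu$. Set
$\Delta=s^{0.01}\delta_0+s^{-0.3}(\delta_1+\delta_2)$. Proposition
\ref{prop:end} with $f=N$ gives $|\mu-\tilde\mu|\leq\Delta\leq s\delta$.

Since $|1-\mu|\leq Ls^{-1/2}$, composing a test function for $\delta_1$ or
$\delta_2$ with the dilation by $1/\mu$ gives a bounded multiple of a
function allowed in Proposition \ref{prop:end} or \ref{prop:area}.
Replacing this dilation by the one by $1/\tilde\mu$ moves the endpoint by
at most $C\Delta|Y|$, and changes $\Omega$ by an area at most
$C\Delta|Y|^2$. By (\ref{eq:Yplus}) and (\ref{eq:Xi}), this changes the
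expectation of the test function by at most $C\Delta$. Hence
$$ \delta_1'\leq C\Delta,\qquad
\delta_2'\leq C(\delta_1+s^{-2}\delta_2+\Delta). $$

For $f=(N-\mu)^2$ we have $|\nabla f|\leq Cs^{-0.45}\omega$. The two new
variances are
$$ \nu^+f/\mu^2\qquad\text{and}\qquad
\big(\tilde\nu^+f-(\mu-\tilde\mu)^2\big)/\tilde\mu^2 , $$
and both are at most $L/s$. By the formula for $1-\mu$, we have
$|\mu-\tilde\mu|\leq Ls^{-0.6}$. So Proposition \ref{prop:end} and Lemma
\ref{lem:half} give
$$ \delta_0'\leq0.7\,\delta_0+Cs^{-0.25}(\delta_1+\delta_2)
+Ls^{-0.1}\Delta . $$
The three bounds combine to
$\delta'\leq0.7\,\delta_0+Cs^{-0.04}\delta\leq\frac34\delta$.
\end{proof}

\section{The scaling limit}\label{scn:limit}

Give the edges of $H_k$ length $s^{-k}$. Its vertex set is then isometric
to the set of terminals of the depth $k$ cells of $H_{k+1}$. Let
$H_\infty$ be the completion of the increasing union of these sets. It is
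compact, being covered by $(bs)^j$ cells of diameter $s^{-j}$.

\begin{thm}\label{thm:limit}
As $k\to\infty$, the cluster $A^{(k)}$ converges in distribution, in the
Hausdorff metric, to a random compact set $\mathcal A\subset H_\infty$.
\end{thm}

The distance $\delta$ does not see the whole law of a profile. We show
that it sees enough.

Regard a profile as a pair $(N,W)$, where $W$ is concave, non-decreasing,
$1$-Lipschitz, zero at $0$ and constant after $N$. Use the uniform
topology for $W$. The laws $\nu_k$ are tight; let $\mathcal L$ be the set
of their limit points. By Theorem \ref{thm:contr}, all laws in
$\mathcal L$ give the same law to $Y$, and the same mean to $I_\kappa$ for
bounded, compactly supported $\kappa$.

Call $\mathcal D\subset[0,\infty)^2$ a \emph{lower set} if it is
relatively open and closed under decreasing either coordinate. The
\emph{stopping point} of a profile is its first point outside
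$\mathcal D$, or its endpoint if there is no such point.

\begin{lem}\label{lem:stop}
For any lower set $\mathcal D$, the stopping point has the same law under
all $\nu\in\mathcal L$.
\end{lem}

\begin{proof}
The mean of $\int(g_1\,dq+g_2\,dw)$ along the profile defines a finite
vector-valued measure. If $g_1,g_2$ are smooth and compactly supported,
Green's formula writes this integral as a function of $Y$ plus $I_\kappa$,
with $\kappa=\partial_qg_2-\partial_wg_1$. So the measure is the same for
all $\nu\in\mathcal L$. The profile meets $\mathcal D$ in an initial
segment. Hence for smooth, compactly supported $f$, the value of $f$ at
the stopping point is $f(0)+\int\mathbf 1_{\mathcal D}\,df$. Its mean is
determined by that measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Fix $j$, and let $\mathcal F_j$ be the set of depth $j$ cells that run
through their whole profile. The union of these cells is within Hausdorff
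distance $s^{-j}$ of $A^{(k)}$. So it suffices to show that the law of
$\mathcal F_j$ converges for each $j$.

We first describe $\mathcal F_j$ in terms of the $(bs)^j$ profiles.
Suppose that a cell $\mathsf c$, of index $i$ in its branch, is at the
point $(q,w)$ of its profile. The time in the race inside its parent is
then $t=B_{i+1}+iq+w$. Let $T_*,Q_*$ refer to the rival branches. If
$t<T_*$, the parent is at the point
$$ \big(P_{i+1}+q+Q_*(t),\ bt/s\big) $$
of its own profile. This is a continuous, non-decreasing function of
$(q,w)$, which does not otherwise involve $\mathsf c$. Repeat this for all
$j$ ancestors. Let $\mathcal D_{\mathsf c}$ be the set of $(q,w)$ for
which $t<T_*$ holds each time. It is a lower set, determined by the other
cells. Barring a tie $t=T_*$, the cell belongs to $\mathcal F_j$ exactly
when its endpoint lies in $\mathcal D_{\mathsf c}$.

This description makes sense for limiting profiles, with the convention
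$Q(T)=S$. The quantity $Q(t)$ is jointly continuous in the profiles and in
$t<T$. So the parent's profile, and the set $\mathcal F_j$, depend
continuously on the profiles wherever there are no ties. Under
$\nu\in\mathcal L$, (\ref{eq:K2}) shows that $\xi_{s-1}$, and hence each
$T_l$, has no atoms. So the normalized law of the parent is again in
$\mathcal L$, and likewise for all ancestors. Each $T_*$ is independent of
the time $t$ with which it is compared, so ties have probability zero.
Thus, along any subsequence on which $\nu_{k-j}\to\nu$, the law of
$\mathcal F_j$ converges to its law under $\nu$.

It remains to show that this law does not depend on $\nu\in\mathcal L$. By
the description above, the state of all cells at the moment when
$\mathsf c$ stops growing is determined by the other profiles and by the
stopping point of $\mathsf c$ for $\mathcal D_{\mathsf c}$. The profile of
$\mathsf c$ is never used again. By Lemma \ref{lem:stop}, changing the law
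of $\mathsf c$ within $\mathcal L$ therefore does not change the law of
the final state. (Applied successively to the ancestors of $\mathsf c$,
this also shows that their endpoint laws are unchanged, so ties remain
null.) Changing the cells one at a time completes the proof.
\end{proof}

\Rem The argument applies to any initial law in $\K$, and by Theorem
\ref{thm:contr} all such laws lead to the same $D$ and the same limit
$\mathcal A$. For example, in noise-reduced DLA an edge must be used by
$h$ particles before it acts. The thresholds are then Gamma variables, and
the normalized initial law is in $\K$ for $h\leq s^\eta$.

\section{Dimension}\label{scn:dim}

In this section $\Lambda=s^D$. We have $c\Lambda^k\leq m_k\leq C\Lambda^k$
and $\Lambda\geq4b$, by Theorem \ref{thm:main}.

\subsection{The limit set}

\begin{thm}\label{thm:dim}
Almost surely, $\mathcal A$ has Hausdorff and Minkowski dimension $D$.
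\end{thm}

\begin{proof}
Call a cell of $H_k$ \emph{started} if it receives charge. This event is
independent of the thresholds of the cell. Let $n_j$ be the number of
started cells of depth $j$. At most $bn_{j-1}$ of them are incomplete.
Since the total charge has mean $m_k$, on average at most $2m_k/m_{k-j}$
are complete and have $N\geq m_{k-j}/2$. A cell has $N<m_{k-j}/2$ with
probability at most $1/2$; this holds directly for an edge, and by
Chebyshev's inequality and Lemma \ref{lem:apriori} otherwise. So
$$ \E n_j\leq b\,\E n_{j-1}+2m_k/m_{k-j}+\tfrac12\E n_j , $$
which gives $\E n_j\leq C\Lambda^j$. By Fatou's lemma, $\mathcal A$ can be
covered by on average $C\Lambda^j$ balls of radius $2s^{-j}$. By
Borel--Cantelli, its upper Minkowski dimension is at most $D$.

For the lower bound, put the charge delivered by each edge at its lower
end, and divide by $m_k$. Along a subsequence these measures converge,
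jointly with the cluster, to a measure $\m$ supported on $\mathcal A$. By
Theorem \ref{thm:main}, $\m\neq0$ almost surely. Upper bounds on the mass
of open sets pass to the limit, and we use two such bounds.

First, by (\ref{eq:K1}), a given cell of depth $i$ with its terminals
removed has mass more than $i^2\Lambda^{-i}$ with probability at most
$2e^{-ci^2}$. So almost surely, for large $i$, no cell of depth $i$ has
such a mass.

Second, fix $\eps>0$ and let $j=\lceil(1+\eps)i\rceil$. Let $O_i$ be the
set of points at distance less than $s^{-j}$ from a terminal of a depth
$i$ cell. In each cell of depth $i$, it is covered by $2b^{j-i}$ cells of
depth $j$. Summing over the started cells,
$$ \E\,\m(O_i)\leq C\Lambda^i\,b^{j-i}\Lambda^{-j}\leq C4^{-\eps i}. $$
So almost surely, $\m$-almost every $x$ lies outside $O_i$ for all large
$i$.

For such $x$ and $i$, the open ball of radius $s^{-j}$ around $x$ lies in
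one cell of depth $i$ and avoids its terminals, so it has mass at most
$i^2\Lambda^{-i}$. The lower local dimension of $\m$ is thus at least
$D/(1+\eps)$ almost everywhere. The mass distribution principle shows that
the Hausdorff dimension of $\mathcal A$ is at least $D$.
\end{proof}

\subsection{Growth from a single seed}

Identify each $H_k$ with a cell of index $\lfloor s/2\rfloor$ in a branch
of $H_{k+1}$. The union is an infinite, locally finite graph. Grow DLA on
it from an end of the edge $H_0$, with particles conditioned to hit the
cluster. When the cluster lies in $H_k$, with $k$ minimal, the next
particle may start anywhere outside $H_{k+1}$. Limits of these hitting
distributions, that is, particles from infinity, are allowed too. Let
$R_t$ be the radius after $t$ particles, in the graph distance.

\begin{thm}\label{thm:radius}
Almost surely $R_t=t^{1/D+o(1)}$.
\end{thm}

\begin{proof}
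The graph $H_{k+1}$ is the union of $H_0$ and, for each $j\leq k$, the
$bs-1$ other cells of depth $1$ in $H_{j+1}$. The cluster enters such a
cell at one terminal, and particles then enter it at the other. The cell
is symmetric under exchanging its terminals. So the number of particles
that attach through its edges is at most a variable distributed as $M_j$,
with equality if the cell is completed.

If $R_t<s^k$, the cluster lies in $H_{k+1}$. By Markov's inequality and
Borel--Cantelli, for all large $k$ this implies $t\leq k^2\Lambda^k$.

If $R_t>3s^k$, then one of the two neighbors of $H_k$ in its branch has
been completed. By (\ref{eq:K2}) and Plancherel's theorem,
$\nu_k[N\leq x]\leq C\sqrt x$. With (\ref{eq:poisson}) this gives
$\Pr[M_k\leq k^{-4}\Lambda^k]\leq Ck^{-2}$. So for all large $k$,
$R_t>3s^k$ implies $t\geq k^{-4}\Lambda^k$. The two implications prove the
theorem.
\end{proof}

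\section{Further research directions}

\begin{enumerate}
\item For small $s$ there is no central limit theorem within a branch. Can
Conjecture \ref{conj:all} be proved with computer assistance? Are there
$b,s$ for which $\RG$ has an attracting periodic orbit?

\item Diamond lattices have unbounded degrees. Adding a cell below and
above the $b$ branches gives graphs of bounded degree. Does our analysis
extend to them?

\item What is the multifractal spectrum of harmonic measure on the limit
$\mathcal A$?

\item On $\Z^d$ a box feels the field along its whole boundary, and its
growth is no longer a time change of an isolated process. The Sierpi\'nski
gasket, whose cells have three terminals, is the simplest case with this
difficulty. Does the growth exponent exist there?
\end{enumerate}

\appendix

\section{A local limit theorem}

The following is a variant of the classical Edgeworth expansion for
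densities (see \cite{BR}). We include a proof because our summands depend
on $s$. Recall that $\varphi$ is the standard Gaussian density on the
plane.

\begin{lem}\label{lem:LLT}
Let $j\leq s^{0.6}$ and $s^{-1/3}\leq\eps\leq s^{-1/10}$. Let $Y_i$,
$j\leq i<s$, be independent endpoints with laws in $\K$, such that the
standard deviation of each $N_i$ lies in
$[(1-\eps)\sigma,(1+\eps)\sigma]$. One of the $Y_i$ may instead be the
constant $y_0$. Then the vector $\hat Z_j$ of (\ref{eq:hat}) has a density
$p$, and for $|\alpha|\leq3$,
$$ |\partial^\alpha p(z)-\partial^\alpha\varphi(z)|\leq
L\eps\,\varphi(z)+s^{-K}\exp(-s^{-2\eta}|z|). $$
\end{lem}

\begin{proof}
By (\ref{eq:K1}), $\|\zeta_i(Y_i)\|_\psi\leq Cs^{\eta-1/2}$. The functions
$\sqrt3x$ and $2-3x$ are orthonormal on $[0,1]$. So $\hat Z_j$ has mean
$O(s^{\eta-1/2})$ and covariance $I+O(\eps)$, and its cumulants of each
fixed order $r\geq3$ are $O(s^{1+r(\eta-1/2)})$. Let $\chi$ be its
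characteristic function. Expand $\log\chi$, and then the exponential, to
an order depending only on $K$. For $|\lambda|\leq s^{2\eta}$ this gives
$$ \chi(\lambda)=e^{-|\lambda|^2/2}\big(1+P(\lambda)\big)+O(s^{-K-2}), $$
where $P$ is a polynomial of bounded degree with coefficients $O(\eps)$.

For any $\lambda$, all but $s/8$ of the indices satisfy
$|\lambda\cdot e_i|\geq c|\lambda|$. For these indices,
$\lambda\cdot\zeta_i(Y_i)$ is a constant plus $x(N_i+\theta\tau_i)$, with
$|x|\geq c|\lambda|/(\sigma\sqrt s)$ and $|\theta|\leq C/s$. So by
(\ref{eq:K2}),
$$ |\chi(\lambda)|\leq\min\Big\{
\exp\big(-cs^{-\eta}\min(|\lambda|^2,s)\big),\
(Cb^2s^3/|\lambda|)^{s/4}\Big\}. $$
Hence the integral of $|\lambda|^3|\chi|$ over $|\lambda|>s^{2\eta}$ is at
most $s^{-K-2}$. By Fourier inversion,
$\partial^\alpha(p-\varphi)=\varphi P_\alpha+O(s^{-K-1})$, where
$P_\alpha$ is again a polynomial of bounded degree with coefficients
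$O(\eps)$. Since $|P_\alpha|\varphi\leq L\eps\varphi+s^{-K-1}$, this
proves the lemma for $|z|\leq s^{2\eta}$.

For larger $z$, write $p=p_1*p_2$, corresponding to the even and odd
indices. By the same argument, $p_1$ and $p_2$ have derivatives up to
order $3$ bounded by $C$. By Bernstein's inequality, each gives mass at
most $2\exp(-cs^{-\eta}|z|)$ to $\{|x|\geq|z|/3\}$. Let $\rho$ be a smooth
cutoff, equal to $1$ on $\{|x|\leq|z|/3\}$ and to $0$ on
$\{|x|\geq2|z|/3\}$. In
$$ p=(\rho p_1)*p_2+((1-\rho)p_1)*p_2 , $$
put the derivatives on $\rho p_1$ in the first term and on $p_2$ in the
second. This gives $|\partial^\alpha p(z)|\leq C\exp(-cs^{-\eta}|z|)$,
which suffices for $|z|>s^{2\eta}$.
\end{proof}

\begin{cor}\label{cor:gauss}
In Lemma \ref{lem:LLT}, the first coordinate $X$ of $\hat Z_j$ can be
coupled with a standard normal $G$ so that
$\Pr[|X-G|>L\eps]\leq s^{3-K}$. Moreover,
$$ \Pr[G_1\leq G_*+Ls^{-1/10}]\leq C/b . $$
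\end{cor}

\begin{proof}
Each tail of $X$ agrees with the corresponding tail of $G$ up to a factor
$1\pm L\eps$ and an additive error $s^{1-K}$. The additive error can be
absorbed in the factor wherever both Gaussian tails exceed $s^{2-K}$. The
logarithm of the smaller Gaussian tail has derivative bounded away from
zero. So the quantile coupling has the required property.

For the second claim, note that
$\Pr[G_1\leq x+Ls^{-1/10}]\leq2\Pr[G_1\leq x]+s^{-K}$ for all $x$, and
that $\Pr[G_1\leq G_*]=1/b$.
\end{proof}

\end{document}
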